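\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ad}{\mathbf{ad}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
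\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notations}{Notations}

\title{Irreducible representations of stated skein algebras\\ at odd roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible representations of the stated skein algebra of every punctured surface, open or closed, at a root of unity of odd order. Korinman and Quesney attached to such a representation a point of a relative $\SL_2$-character variety, its classical shadow. For every point, including the reducible and the central characters, we list the representations lying over it and compute their dimensions. This determines the Azumaya loci. For an unpunctured closed surface of genus at least three, the Azumaya locus is the set of irreducible characters, as conjectured by L\^e and Yu and contrary to a statement in the literature.
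\end{abstract}

\section{Introduction}

We use \emph{punctured surfaces} $\bS=(\Sigma,\cP)$ in the sense of Korinman and Quesney \cite{KQ}. Thus $\Sigma$ is a compact oriented surface, here assumed connected, and the finite set $\cP$ meets every boundary circle. The components of $\partial\Sigma\setminus\cP$ are the \emph{boundary arcs}. The words \emph{open} and \emph{closed} refer to whether $\partial\Sigma$ is nonempty or empty, so a closed surface may have punctures.

Let $\omega\in\C$ be a root of unity of odd order $N\geq3$, and let $\cS(\bS)=\cS_\omega(\bS)$ be the stated skein algebra. By \cite[Theorems 1.2 and 1.3]{KQ}, which extend \cite{BW1}, there is a central embedding $j:\cS_{+1}(\bS)\hookrightarrow\cS(\bS)$ whose source is the ring of functions on the relative character variety $\cX(\bS)$. Each irreducible representation therefore determines a point of $\cX(\bS)$, its \emph{classical shadow}. In this paper we describe every fiber of this map.

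\subsubsection*{Historical background}

\textit{Closed surfaces.} Classical shadows were introduced by Bonahon and Wong \cite{BW1} in order to classify irreducible representations. Frohman, Kania-Bartoszynska and L\^e computed the center and the PI-degree \cite{FKL1,FKL2}. They showed that a generic central character lies in the \emph{Azumaya locus}, the open set of those carried by an irreducible representation of maximal dimension. This locus contains the irreducible characters when $\cP=\emptyset$ \cite{GJS}, and the smooth points of the sliced character varieties in general \cite{FKL3}. Yu determined it for the once-punctured torus and the four-punctured sphere \cite{Yu2}. Diagonal characters were studied by Karuo and Korinman \cite{KK1}. The Witten--Reshetikhin--Turaev (WRT) representation is irreducible with central shadow \cite{BW2}. As far as we know, the other irreducible representations with central shadow were undetermined in every genus $g\geq2$.

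\medskip\noindent
\textit{Open surfaces.} The center and the PI-degree of L\^e's algebras \cite{Le} were computed by Yu \cite{Yu1}, and by Baseilhac, Faitg and Roche \cite{BFR} for one boundary arc and any simple gauge group. The Azumaya locus for one boundary arc and no inner puncture was found in \cite{GJS}. Karuo and Korinman \cite{KK2} classified the representations of the \emph{reduced} stated skein algebras of most open surfaces. They also obtained partial results on the unreduced algebras when each boundary circle has one puncture. See \cite{Ko} for a survey of the classification problem.

\subsubsection*{Main results}

Put $q=\omega^{-4}$ and $G=\SL_2(\C)$, and let $T_N$ be the Chebyshev polynomial. For an inner puncture $p$, let $\gamma_p$ be the peripheral curve. A point $\rho\in\cX(\bS)$ has a holonomy $x_p\in G$ around $p$. Its sign is normalized so that $j(\gamma_p)=T_N(\gamma_p)$ takes the value $-\tr x_p$. For closed surfaces, this amounts to identifying $\cX(\bS)$ with the character variety by means of a spin structure on $\Sigma$.

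\begin{definition}
A \emph{color} of $x\in G$ is a pair $(z,d)$ of the following form.
\begin{itemize}
\item If $x\neq\pm1$, then $d=N$ and $z$ is a root of $T_N(z)=-\tr x$.
\item If $x=\eta\in\{\pm1\}$, then $1\leq d\leq N$ and $z=-\eta(q^d+q^{-d})$.
\end{itemize}
A \emph{coloring} of $\rho$ is a choice of a color $(z_p,d_p)$ of $x_p$ for each inner puncture $p$.
\end{definition}

In the two theorems below, representations are counted up to isomorphism, and $\gamma_p$ acts by $z_p$ on those attached to a given coloring.

For a boundary puncture $p$, the \emph{bad arc} $b_p$ is the corner arc around $p$ with state $+$ on the boundary arc ending at $p$ and state $-$ on the one starting at $p$. Let $J(\rho)$ be the set of boundary punctures with $j(b_p)(\rho)=0$. Let $e(\rho)$ be the number of boundary circles having an even number (possibly zero) of punctures outside $J(\rho)$.

\begin{theorem}\label{thm:open}
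Let $\bS$ be open, with $\ell$ boundary arcs, and let $\rho\in\cX(\bS)$. The irreducible representations of $\cS(\bS)$ with shadow $\rho$ consist of exactly $N^{e(\rho)}$ representations for each coloring of $\rho$. They have dimension
\[
N^{\frac12\left(3\ell-3\chi(\Sigma)-|J(\rho)|-e(\rho)\right)}\prod_pd_p .
\]
\end{theorem}

Now let $\bS$ be closed, of genus $g$, with $n\geq0$ punctures. Write $[d]_t=(t^d-t^{-d})/(t-t^{-1})$ and $s=t^N$. For a rational function $f$, put $\langle f\rangle=\frac1N\sum_{\zeta^N=1}f(\zeta t)$, which is a rational function of $s$. Given a coloring, let $\nu$ be the number of even $d_p$, and set
\begin{align*}
\Phi(t)&=N^g\,[N]_t^{2g-2}\prod_p[d_p]_t,\\
v&=\Bigl|\Bigl(\frac N4\Bigr)^{g-1}\sum_{i=1}^{(N-1)/2}\Bigl(\sin\frac{2\pi i}N\Bigr)^{2-2g-n}\prod_p\sin\frac{2\pi id_p}{N}\Bigr|,\\
\Theta(s)&=\langle\Phi\rangle-\frac v2\Bigl((2+s+s^{-1})^{g-1}+(-1)^\nu(2-s-s^{-1})^{g-1}\Bigr).
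\end{align*}
If $\rho$ is diagonal, write $x_p=\diag(y_p,y_p^{-1})$, orienting the $\gamma_p$ coherently so that $\prod y_p=1$. When $y_p=\pm1$, put $\zeta_p=y_p$. Otherwise define $\zeta_p$ by $\zeta_p^N=y_p$ and $z_p=-\zeta_p-\zeta_p^{-1}$.

\begin{theorem}\label{thm:closed}
Let $\bS$ be closed and let $\rho:\pi_1(\Sigma\setminus\cP)\to G$ be semisimple. The following is a complete list, without repetition, of the irreducible representations of $\cS(\bS)$ with shadow $[\rho]$.
\begin{enumerate}
\item If $\rho$ is irreducible, each coloring gives one representation, of dimension $N^{3g-3}\prod_pd_p$.
\item If $\rho$ is diagonal and not central, each coloring gives one representation for every $m\in\Z$ such that $q^m=\prod_p\zeta_p$ and $t^m$ occurs in $\Phi$. Its dimension is the coefficient of $t^m$.
\item If $\rho$ is central, then $\Theta=\sum_{k\geq1}\theta_k[k]_s$ with integers $\theta_k\geq0$. Each coloring gives one representation of dimension $\theta_k$ for every $k$ with $\theta_k\neq0$. If all $d_p$ are odd and $v\neq0$, it gives one more, a WRT representation of dimension $v$.
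\end{enumerate}
\end{theorem}

For example, let $\cP=\emptyset$. In genus $2$, a central character carries exactly two irreducible representations, of dimensions $(N^3-N)/24$ and $(11N^3+N)/12$. In genus $3$, a non-central diagonal character carries exactly three: one of dimension $(2N^6+N^4)/3$ and two of dimension $(N^6-N^4)/6$.

\begin{corollary}\label{cor}
Consider an irreducible representation of $\cS(\bS)$ with shadow $\rho$.
\begin{enumerate}
\item For $\bS$ open, it has maximal dimension if and only if all $d_p=N$ and each boundary circle contains either no point of $J(\rho)$, or one point of $J(\rho)$ and an even number of punctures in all.
\item For $\bS$ closed with $2g-2+n\geq3$, it has maximal dimension if and only if all $d_p=N$ and $\rho$ is irreducible.
\end{enumerate}
\end{corollary}

So for $\cP=\emptyset$ and $g\geq3$ the Azumaya locus is the smooth locus, as conjectured by L\^e and Yu \cite{LY1}. \emph{This contradicts \cite[Theorems 1.2 and 1.3]{KK1} for $g\geq3$}; for $g=2$ we recover those statements. It is asserted there that the $N^{3g-3}$-dimensional representations coming from the non-semisimple TQFT of \cite{BCGP} are irreducible. However, these state spaces are $\Z$-graded, curves act in degree zero, and more than one degree occurs as soon as $g\geq3$. The graded Verlinde formula of \cite{BCGP} is the counterpart of our $\langle\Phi\rangle$. Our first item also differs from the criterion of \cite{KK2} for unreduced algebras, in that a non-central holonomy of trace $\pm2$ is no obstruction.

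By Barrett's isomorphism \cite{Ba}, Theorem \ref{thm:closed} also covers the Kauffman parameters of order $2N$. We do not treat Kauffman parameters of order divisible by $4$, nor non-semisimple modules.

\subsubsection*{Plan of the paper}

Section 2 proves Theorem \ref{thm:open}. We split off the punctures with central holonomy, as was done for reduced algebras in \cite{KK2}, and then move $\rho$ along its symplectic leaf into a quantum torus chart of L\^e and Yu. The use of Poisson orders follows \cite{BG,GJS,MNTY}. Section 3 proves Theorem \ref{thm:closed} and Corollary \ref{cor}. As in \cite{GJS}, the closed algebra is viewed as a ring of invariants. The main point is that each of its simple modules is either a WRT representation or the ``projective part'' of the invariants of a simple equivariant module. The appendix contains two character computations, one of which rests on a theorem of Ostrik.

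\begin{notations}
We write $\cZ(\bS)$ for the image of $j$. For a module or algebra $M$ over $\cZ(\bS)$, its fiber at $\rho$ is $M_\rho$. The diagonal torus of $G$ is $T$. Sums are implicit in Sweedler's notation.
\end{notations}

\section{Stated skein algebras of open surfaces}

\subsection{Definitions and general properties}

We refer to \cite{Le,KQ} for the skein relations. Let $U$ be the De Concini--Kac quantum group with generators $E,F,K^{\pm1}$, and let $\fu=U/(E^N,F^N,K^N-1)$. Let $\cC$ be the braided category of finite-dimensional comodules over $\cO_q=\cO_q[\SL_2]$, the algebra of the bigon. These are the type $1$ modules over Lusztig's quantum group, and $U$ acts on them through $\fu$. A boundary arc makes $\cS(\bS)$ an algebra in $\Ind\cC$. The weight of a diagram is the sum of its states on this arc.

Let $\bA$ be the once-punctured monogon, and let $\bH$ be the one-holed torus with one boundary arc. We use the following known facts.

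\medskip\noindent\textbf{Frobenius morphism} \cite{KQ,FKL1,Yu1}. The map $j$ commutes with splitting morphisms and with filling in a puncture. The algebra $\cS(\bS)$ is a finite $\cZ(\bS)$-module.

\medskip\noindent\textbf{Fusion} \cite{CL}. Let $\bS_1\circledast\bS_2$ be obtained by gluing $\bS_1$ and $\bS_2$ to two sides of a triangle. Its algebra is the braided tensor product of $\cS(\bS_1)$ and $\cS(\bS_2)$.

\medskip\noindent\textbf{The punctured monogon} \cite{CL,BR,DCK}. Inverting the bad arc $b$ turns $\cS(\bA)$ into $U$ with its adjoint action. Here $b$ becomes $K^{\pm1}$, the ring $\cZ(\bA)=\cO[G]$ becomes $\C[E^N,F^N,K^{\pm N}]$, and the peripheral curve becomes the Casimir element
\[
\Omega=-(q-q^{-1})^2FE-qK-q^{-1}K^{-1}.
\]
The counit $\epsilon$ corresponds to filling in the puncture. For $x$ in the \emph{big cell} $\{j(b)\neq0\}\subset G$, the fiber $U_x=\cS(\bA)_x$ is a quotient of $U$ of dimension $N^3$, and $U_1=\fu$. Its simple modules correspond to the colors $(z,d)$ of $x$: the dimension is $d$ and $\Omega$ acts by $z$. If $x$ is diagonal, then $E^N=F^N=0$ in $U_x$ and $K^N$ is a fixed diagonal entry of $x$.

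\medskip\noindent\textbf{One boundary arc} \cite{Fa,BFR,GJS}. Suppose $\bS$ has a single boundary arc. Then $\cX(\bS)=G^r$, where $r$ is the rank of $\pi_1(\Sigma\setminus\cP)$, and the coaction on $\cZ(\bS)$ is conjugation. A system of $r$ disjoint arcs freely generating the fundamental group gives, by multiplication, an isomorphism $\cS(\bA)^{\otimes r}\cong\cS(\bS)$ of comodules and of $\cZ(\bS)$-modules. The collar of the boundary gives an algebra map $\mu:\cS(\bA)\to\cS(\bS)$. It commutes with $j$, induces the \emph{boundary holonomy} $G^r\to G$, and is a \emph{moment map}:
\begin{equation}\label{eq:moment}
\mu(h)\,y=(h_1\cdot y)\,\mu(h_2).
\end{equation}
When the boundary holonomy $x$ of $\rho$ lies in the big cell, we get a moment map $\mu:U\to U_x\to\cS(\bS)_\rho$.

\subsection{Splitting off a factor}

The next lemma is a fiberwise form of Alekseev's morphism \cite{Al,BFR}.

\begin{lemma}\label{lem:untwist}
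Let $\bS=\bS_1\circledast\bS_2$ and $\rho=(\rho_1,\rho_2)$. Suppose that $\bS_1$ has one boundary arc and that the boundary holonomy of $\rho_1$ is diagonal. Then there is a weight-preserving isomorphism
\[
\cS(\bS_1)_{\rho_1}\otimes\cS(\bS_2)_{\tau\rho_2}\cong\cS(\bS)_\rho
\]
that fixes the peripheral curves, where $\tau\in T$ acts at the glued arc. If $(\bS_2,\rho_2)$ satisfies the same hypotheses, then $\mu$ corresponds to $(\mu_1\otimes\mu_2)\Delta$.
\end{lemma}

\begin{proof}
Put $B_1=\cS(\bS_1)_{\rho_1}$ and $B_2=\cS(\bS_2)$. Since $\mu_1(K^N)$ is a scalar, we can extend the moment map $\mu_1$ to $K^{1/2}$ by a multiple of $\mu_1(K)^{(N+1)/2}$.

Write the $R$-matrix with its divided powers in the leg that acts on $B_2$. It defines a coaction $y\mapsto y_{-1}\otimes y_0$ of $U[K^{1/2}]$ on $B_2$, which makes $B_2$ a Yetter--Drinfeld algebra. The cross relation of the braided tensor product reads
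\[
yx=(y_{-1}\cdot x)\,y_0=\mu_1(y_{-2})\,x\,\mu_1(Sy_{-1})\,y_0\qquad(x\in B_1,\ y\in B_2).
\]
Hence $\varphi(y)=\mu_1(Sy_{-1})y_0$ commutes with $B_1$, and it follows that $\varphi$ is multiplicative. As $y=\mu_1(y_{-1})\varphi(y_0)$, the map $x\otimes y\mapsto x\varphi(y)$ is an isomorphism from the ordinary tensor product to the braided one. It preserves weights and fixes the invariant elements of $B_2$.

If $y\in\cZ(\bS_2)$, then $y_{-1}$ involves only $N$-th powers of the generators. Since $\mu_1(E^N)=\mu_1(F^N)=0$, the map $\varphi$ acts on $\cZ(\bS_2)$ as an element of $T$. Passing to fibers gives the first claim.

By the Yetter--Drinfeld condition, $\mu'=(\mu_1\otimes\varphi\mu_2)\Delta$ satisfies \eqref{eq:moment}. For two moment maps, $h\mapsto\mu(Sh_1)\mu'(h_2)$ is an algebra map from $U$ to the center. Such a map kills $E$, $F$ and $K^2-1$. It also kills $K^N-1$, because boundary holonomies multiply under fusion. So it is the counit, and $\mu=\mu'$.
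\end{proof}

\subsection{Moving into a chart}

In this subsection $\bS$ is open, has $n$ inner punctures, and is neither the monogon nor the bigon. Let $\cE$ be a maximal family of disjoint, nontrivial, pairwise non-isotopic arcs joining boundary punctures. It contains the set $\cE_\partial$ of boundary arcs. For $\alpha\in\cE$, push the endpoints of $\alpha$ backwards along the boundary and give them the state $+$. This defines $X_\alpha\in\cS(\bS)$. We identify each boundary arc with its initial puncture.

\begin{proposition}[L\^e--Yu \cite{LY2}, Yu \cite{Yu1}]\label{prop:chart}
The elements $X_\alpha$ and $b_p$, which are $3\ell-3\chi(\Sigma)+2n$ in number, commute up to powers of $\omega$. The localization $\cS(\bS)[X_\alpha^{-1}]$ is generated over $\C[\gamma_p]$ by the $X_\alpha^{\pm1}$ and the $b_p$, with no other relation.

Moreover, after a change of basis over $\Z[\frac12]$, the exponent of a monomial is a pair $(k,\hat k)$, indexed by $\cE$ and $\cE_\partial$, with the following properties.
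\begin{enumerate}
\item The vector $\hat k$ is the exponent of the bad arcs.
\item The monomial commutes with all $X_\alpha$ if and only if $2k\equiv\Pi(k|_{\cE_\partial}-2\hat k)\pmod N$. Here $\Pi$ is an integer matrix such that $(\Pi w)(a)=w(a)+w(a')$ for $a\in\cE_\partial$, where $a'$ is the neighbor of $a$ on a fixed side.
\item If this holds, it commutes with $b_a$ if and only if $k(a)\equiv0\pmod N$.
\end{enumerate}
\end{proposition}

The second part is the matrix computation in \cite[Section 4.1]{Yu1}. The first part is stated in \cite{LY2} with the $b_p$ inverted as well, so we recall why this is not needed. Diagrams with only $+$ states lie in the algebra generated by the $X_\alpha^{\pm1}$ and the $\gamma_p$ \cite{LP}. If a basis diagram $D$ has a $-$ state on $a$, then its first endpoint on $a$ has state $-$. The boundary relation writes $DX_a$ as a combination of $D'b_a$ and $D''$, where $D'$ and $D''$ have fewer $-$ states, and induction applies.

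Up to nonzero scalars, $j(X_\alpha)=X_\alpha^N$ and $j(b_p)=b_p^N$. The \emph{chart} is the open set of $\cX(\bS)$ where all the $j(X_\alpha)$ are nonzero. We give $\cX(\bS)$ the skein Poisson bracket, which is computed in \cite{KQ} from crossing resolutions and height exchanges.

\begin{lemma}\label{lem:leaf}
If no $x_p$ is central, the symplectic leaf through $\rho$ meets the chart.
\end{lemma}

\begin{proof}
We work in $\cS_{+1}(\bS)$. The closure of the leaf is cut out by a Poisson prime ideal $\mathfrak p$ \cite[Section 3]{BG}. It suffices to show that $\alpha_{++}\notin\mathfrak p$ for every nontrivial arc $\alpha$. Suppose that $\alpha_{++}\in\mathfrak p$.

\textit{Step 1: corner arcs.} Let $a$ be a boundary arc containing an endpoint of $\alpha$, and let $a'$ be the next one. Let $c_{\varepsilon\varepsilon'}$ be the corner arc from $a$ to $a'$, with state $\varepsilon$ on $a$. Let $F_a$ be the derivation that changes one $+$ on $a$ into $-$, and let $E_{a'}$ be the one that changes one $-$ on $a'$ into $+$. The corner arc is disjoint from any given diagram, so only height exchanges contribute to its brackets. For $y$ homogeneous in the weights they give
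\[
\{c_{-\varepsilon},y\}=\lambda\,c_{+\varepsilon}F_a(y)+\lambda'c_{-\varepsilon}\,y+\lambda''c_{--}E_{a'}(y),\qquad\lambda\neq0,
\]
with scalars $\lambda,\lambda',\lambda''$. The elements $c_{++}$ and $c_{+-}$ generate the unit ideal. Therefore $y,E_{a'}(y)\in\mathfrak p$ implies $F_a(y)\in\mathfrak p$.

If the other endpoint of $\alpha$ is not on $a$, we get $\alpha_{-+}\in\mathfrak p$. This contradicts $\det(\alpha_{\varepsilon\varepsilon'})=1$. So both endpoints lie on $a$. Applying the implication twice gives $\alpha_{+-}+\alpha_{-+}\in\mathfrak p$ and $\alpha_{--}\in\mathfrak p$. This means that the holonomy of the loop $\alpha$ is constant and equal to $\pm1$ on the leaf.

\textit{Step 2: loops.} Let $\alpha$ be any nontrivial arc from $a$ to $a$ with holonomy $\pm1$ on the leaf. Let $\beta$ be an arc with no endpoint between those of $\alpha$. The brackets of the entries of $\beta$ and $\alpha$ vanish on the leaf. So do their boundary terms, since these only involve infinitesimal conjugations of the holonomy of $\alpha$. Hence the crossing terms sum to zero. Each of them is, up to sign, the tensor product of the two holonomies with the Casimir tensor $\mathsf c\in\mathfrak{sl}_2^{\otimes2}$ inserted at the crossing.

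If $\alpha$ is nonseparating, or if it cuts off a part of $\partial\Sigma$ other than a segment of $a$, we can choose $\beta$ crossing $\alpha$ once. A single crossing term is nonzero, which is a contradiction.

Otherwise $\alpha$ bounds a subsurface containing a simple loop $\delta$ that is either peripheral or nonseparating. Let $\beta$ start on $a$, cross $\alpha$, go around $\delta$ and return the same way. The two crossing terms cancel only if the holonomy of $\delta$, acting on the first factor, commutes with $\mathsf c$. So this holonomy is $\pm1$ on the leaf. For $\delta$ peripheral this contradicts the hypothesis. For $\delta$ nonseparating it contradicts the previous case, applied to $\beta$.
\end{proof}

\subsection{The general case: proof of Theorem \ref{thm:open}}

\paragraph{Step 1: punctures with central holonomy.}
Suppose $x_p=\pm1$. Write $\bS=\bA\circledast\bS'$, where $\bS'$ is $\bS$ with $p$ filled in. Lemma \ref{lem:untwist} gives $\cS(\bS)_\rho\cong U_{x_p}\otimes\cS(\bS')_{\rho'}$. The values of the bad arcs at $\rho$ and $\rho'$ differ by nonzero factors, so $J(\rho')=J(\rho)$. The theorem for $(\bS',\rho')$ thus implies it for $(\bS,\rho)$, and we may assume that no $x_p$ is central.

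The theorem is trivial for the monogon. For the bigon it is the classical list of simple $\cO_q$-modules \cite{DL}: according as $|J|=0,1,2$ there are $N,1,N$ of them, of dimension $N,N,1$. We now exclude these two surfaces.

\paragraph{Step 2: reduction to the chart.}
Lift $\cS(\bS)$ to the algebra over $\C[\xi^{\pm1}]$ with generic parameter $\xi$. Commutators with lifts of elements of $\cZ(\bS)$, divided by $\xi-\omega$, define derivations of $\cS(\bS)$ that kill the $\gamma_p$. The first part of Proposition \ref{prop:chart} holds for generic $\xi$. Computing with the $X_\alpha^N$ and $b_p^N$, we see that the induced bracket on $\cZ(\bS)$ is a nonzero multiple of the skein bracket. So $\cS(\bS)$ and its quotients by the ideals $(\gamma_p-z_p)_p$ are Poisson orders.

By \cite[Theorem 4.2]{BG}, the fibers of a Poisson order at two points of a symplectic leaf are isomorphic. Each $b_p$ commutes with every diagram up to a power of $\xi$, so it generates a Poisson ideal, and $J$ is constant on leaves. By Lemma \ref{lem:leaf} we may assume that $\rho$ lies in the chart.

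\paragraph{Step 3: counting.}
Fix the $z_p$ and put $J=J(\rho)$. For $p\in J$, the element $b_p$ is normal and nilpotent in the fiber, so it acts by zero on simple modules. By Proposition \ref{prop:chart}, what remains is a twisted group algebra of $(\Z/N)^h$, with $h=3\ell-3\chi(\Sigma)+2n-|J|$. If its commutation form has radical $R$, it has $|R|$ simple modules, each of dimension $(N^h/|R|)^{1/2}$.

The radical is given by the equations $2k=\Pi w$, where $w=k|_{\cE_\partial}-2\hat k$, together with $\hat k(a)=0$ for $a\in J$ and $k(a)=0$ for $a\notin J$. The vector $w$ determines $(k,\hat k)$, and the conditions on it are
\[
w(a')=w(a)\quad(a\in J),\qquad w(a')=-w(a)\quad(a\notin J).
\]
Since $N$ is odd, a boundary circle contributes a factor $\Z/N$ if the number of sign changes around it is even, and nothing otherwise. Hence $|R|=N^{e(\rho)}$. As all $d_p$ equal $N$, this proves the theorem.\qed

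\section{Skein algebras of closed surfaces}

Until Section \ref{sec:fill}, $\bS$ is closed with $n\geq1$. Open one puncture $p_0$ into a boundary circle with a single boundary arc $a$, and call the result $\bS^*$. It is the fusion of $g$ copies of $\bH$ and $n-1$ copies of $\bA$. Put
\[
L=\cS(\bS^*),\qquad S=\cS(\bS),\qquad r=2g+n-1 .
\]
Gluing a monogon to $a$ and applying \cite[Theorem 1.1]{KQ} gives $S=L^{\inv}$, the algebra of invariants in $\Ind\cC$. Also $\gamma_{p_0}=\mu(\Omega)$.

We recall the structure of $\cC$ (see \cite{An,Os}). For $1\leq d\leq N$, let $W_d$ be the simple object with character $[d]_t$, and put $W=W_2$. The simple objects are the $W_d\otimes\Fr(\C^k)$, where $\Fr(\C^k)$ is the Frobenius pull-back of the $k$-dimensional simple $G$-module. Projective and injective objects coincide. They form the tensor ideal generated by $W_N$, which is the image of the Jones--Wenzl idempotent $f_{N-1}$. The projective cover $Q$ of the unit object is also its injective hull, and is a summand of $W_N\otimes W^{\otimes(N-1)}$.

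\subsection{Equivariant modules}

Let $\cA$ be the category of left $L$-modules in $\Ind\cC$. Let $v_0$ span the invariants of $Q$. For $M\in\Ind\cC$, put
\[
M^\natural=\{f(v_0):f\in\Hom(Q,M)\}\subset M^{\inv}.
\]
The functor $M\mapsto M^\natural$ commutes with direct sums and preserves surjections. If $M$ is projective, then $M^\natural=M^{\inv}$. The space $I=L^\natural$ is a two-sided ideal of $S$. The following is a variant of the usual correspondence between the simple modules of a ring and those of a corner ring.

\begin{lemma}\label{lem:natural}
The map $Y\mapsto Y^\natural$ is a bijection from the simple objects of $\cA$ with $Y^\natural\neq0$ to the simple $S$-modules not killed by $I$.
\end{lemma}

\begin{proof}
Let $Y$ be simple and $0\neq y\in Y^\natural$. The morphism $L\to Y$, $x\mapsto xy$, is onto, so $Y^\natural=Iy$. Hence $Y^\natural$ is a simple $S$-module and is not killed by $I$.

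Let $Y'\not\cong Y$ be simple and $0\neq y'\in Y'^\natural$. Then $x\mapsto(xy,xy')$ maps $L$ onto $Y\oplus Y'$, so some $x\in I$ satisfies $xy=y$ and $xy'=0$. No $S$-isomorphism can therefore send $y$ to $y'$.

Finally, let $\mathfrak m\subset S$ be a maximal left ideal with $I\not\subset\mathfrak m$. The subobject $L\mathfrak m$ is a quotient of a sum of copies of $L$, so $(L\mathfrak m)^\natural=I\mathfrak m\subset\mathfrak m$. Thus $L\mathfrak m\neq L$. Let $Y$ be a simple quotient of $L/L\mathfrak m$, and let $y$ be the class of $1$. Since $I+\mathfrak m=S$, we get $Y^\natural=Iy=Sy\cong S/\mathfrak m$.
\end{proof}

\subsection{The Witten--Reshetikhin--Turaev quotient}

An unstated tangle with $m$ endpoints on $a$ defines a morphism $W^{\otimes m}\to L$, by letting the states vary.

\begin{lemma}\label{lem:full}
These morphisms span $\Hom(W^{\otimes m},L)$. The ideal $I$ is spanned by the skeins containing the idempotent $f_{N-1}$.
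\end{lemma}

\begin{proof}
Filter $L$ by the number of endpoints. By L\^e's basis theorem, the $k$-th graded piece is a sum of copies of the dual Weyl module $\nabla(k)$, one for each simple diagram $D$ with $k$ endpoints. The morphism defined by $D$ lifts the projection $W^{\otimes k}\to\nabla(k)$. The kernel of this projection has a good filtration, and $W^{\otimes m}$ is tilting. So every morphism $W^{\otimes m}\to\nabla(k)$ lifts to $W^{\otimes k}$, where it is a combination of Temperley--Lieb diagrams. Induction on $k$ proves the first claim.

Since $Q$ is a summand of $W_N\otimes W^{\otimes(N-1)}$, it follows that each element of $I$ is a skein containing $f_{N-1}$. Conversely, pull such an idempotent towards $a$. This exhibits the skein as the image of an invariant of the projective object $W_N\otimes W_N$.
\end{proof}

The group $H^1(\Sigma\setminus\cP;\Z/2)$ acts on $S$ by changing the signs of curves. This action commutes with $j$, and it is simply transitive on the $2^r$ central characters.

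\begin{proposition}\label{prop:wrt}
The simple $S/I$-modules have central shadows. Over a central character they are the WRT representations listed in Theorem \ref{thm:closed}(3).
\end{proposition}

\begin{proof}
By \cite{BW1}, $j$ threads $T_N$ along any knot. We have $T_N(x)^2-4=(x^2-4)S_{N-1}(x)^2$, where threading the Chebyshev polynomial $S_{N-1}$ amounts to inserting $f_{N-1}$. So the shadow of a simple $S/I$-module has all its traces equal to $\pm2$, and is central.

Using \cite{Ba}, apply the $\mathrm{SO}(3)$ TQFT of \cite{BHMV}. Give each puncture the even color $d_p-1$, where $d_p<N$ is odd. This yields an $S/I$-module $\mathcal V_d$ of dimension $v$, on which $\gamma_p$ acts by $-q^{d_p}-q^{-d_p}$. Let $\mathcal H$ be the genus $r$ handlebody obtained by thickening the complement of discs around $\cP$. Skeins in $\mathcal H$ span the TQFT space of $\partial\mathcal H$. By the splitting theorem of \cite{BHMV}, this space is $\bigoplus_d\End(\mathcal V_d)$. So $S$ surjects onto this algebra. Its dimension $\delta$ is the number of admissible even colorings of a spine of $\mathcal H$.

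Twist the nonzero $\mathcal V_d$ by $H^1(\Sigma\setminus\cP;\Z/2)$. The resulting simple modules are distinguished by their shadows and by the $z_p$, and the squares of their dimensions sum to $2^r\delta$.

On the other hand, the fusion rules show that $S/I$ is spanned by the admissible colorings of the spine by $0,\dots,N-2$. The odd edges of such a coloring form a cycle mod $2$. Replacing $c$ by $N-2-c$ along this cycle gives an admissible even coloring, and the operation is reversible. So $\dim S/I\leq2^r\delta$, and there is no other simple module.
\end{proof}

\subsection{Fibers over closed orbits}

Let $\rho\in G^r$ be semisimple, and diagonal if it is reducible. Its stabilizer $H$ is $\{\pm1\}$, $T$ or $G$. Let $\cC_H$ be the category of finite-dimensional comodules over the quotient of $\cO_q$ by the ideal of $H$ in the Frobenius subalgebra $\cO[G]$. Explicitly:
\begin{itemize}
\item $\cC_{\{\pm1\}}$ consists of the $\fu$-modules equipped with a parity;
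\item $\cC_T$ consists of the $\Z$-graded $\fu$-modules with $K=q^{\deg}$ and $\deg E=-\deg F=2$;
\item $\cC_G=\cC$.
\end{itemize}
The object $Q$ remains the projective cover and the injective hull of the unit in $\cC_H$, and $M^\natural$ is defined there as before.

\begin{lemma}\label{lem:descent}
Every simple object of $\cA$ is killed by the ideal of a unique closed $G$-orbit in $G^r$. The functor $Y\mapsto Y_\rho$ identifies those attached to the orbit of $\rho$ with the simple $L_\rho$-modules in $\cC_H$. It identifies $Y^{\inv}$ with $Y_\rho^{\inv}$ and $Y^\natural$ with $Y_\rho^\natural$. If nonzero, the latter module has shadow $[\rho]$.
\end{lemma}

\begin{proof}
A simple object $Y$ is finite over $\cZ(\bS^*)$, and its annihilator is $G$-stable. So its support contains a closed orbit, with ideal $\mathfrak a$. By Nakayama's lemma the subobject $\mathfrak aY$ is proper, hence zero.

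The ring $B$ of functions on the orbit of $\rho$ is a coideal subalgebra of $\cO[G]$. The algebra $\cO_q$ is faithfully flat over $\cO[G]$ \cite{DL}, hence over $B$. By Takeuchi's theorem \cite[Theorem 1]{Ta}, $Y\mapsto Y_\rho$ is then an equivalence from $B$-modules in $\Ind\cC$ to $\Ind\cC_H$, with induction as its inverse. It is compatible with $L$-module structures, and $\Hom_\cC(M,Y)=\Hom_{\cC_H}(M,Y_\rho)$ for $M\in\cC$.
\end{proof}

In this equivalence $Y\otimes_B\cO_q\cong Y_\rho\otimes\cO_q$. So $\dim Y_\rho$ is the rank of $Y$ over $B$, and it does not depend on the point chosen in the orbit.

\begin{lemma}\label{lem:proj}
If $\rho$ is not central, every finite-dimensional $L_\rho$-module $Y$ in $\cC_H$, or in $\fu$-modules, is projective in that category. In particular $Y^\natural=Y^{\inv}$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:wrt}, some element of $I$ maps to $1$ in $L_\rho$. So the unit of $L_\rho$ factors through $Q$, and the identity of $Y$ factors as $Y\to Q\otimes Y\to L_\rho\otimes Y\to Y$.
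\end{proof}

From now on we choose $\rho$ in its orbit so that its boundary holonomy $x$ lies in the big cell. This is automatic when $\rho$ is diagonal. The only bad arc of $\bS^*$ is then nonzero at $\rho$. By Theorem \ref{thm:open}, there is one simple $L_\rho$-module $V$ for each choice of colors at the punctures $p\neq p_0$, and
\begin{equation}\label{eq:dimV}
\dim V=N^{3g}\prod_{p\neq p_0}d_p .
\end{equation}

\begin{lemma}\label{lem:VV}
The simple $L_\rho$-modules in $\fu$-modules are the $V\otimes V_0$, where $V$ is a simple $L_\rho$-module and $V_0^*$ is a simple $U_x$-module. They are indexed by the colorings of $\rho$, and $\gamma_p$ acts on their invariants by $z_p$.
\end{lemma}

\begin{proof}
Let $Y$ be an $L_\rho$-module in $\fu$-modules. By \eqref{eq:moment}, the formula
\[
h*y=\mu(Sh_1)(h_2y)
\]
defines an action of $U$ that commutes with $L_\rho$, and $hy=\mu(h_1)(h_2*y)$. The original action factors through $\fu$ exactly when the characters of the Hopf algebra $\C[E^N,F^N,K^{\pm N}]$ given by $\mu$ and by $*$ are inverse to each other. This gives the list. The invariants of $V\otimes V_0$ are $\Hom_U(V_0^*,V)$. On them $\gamma_{p_0}=\mu(\Omega)$ acts as $\Omega$ does on $V_0^*$.
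\end{proof}

We also need the simple module of a handle. If $\rho\in\cX(\bH)$ has boundary holonomy in the big cell, then $\cS(\bH)_\rho$ has dimension $N^6$ and a simple module of dimension $N^3$. So it is a matrix algebra, as was first shown in \cite{GJS}.

\begin{lemma}\label{lem:handle}
For $\rho$ trivial, the simple $\cS(\bH)_\rho$-module is a module in $\cC$, isomorphic as a graded $\fu$-module to the adjoint representation $\ad$ of $\fu$. For any $\rho\in T^2$, it has a grading compatible with the weights, with character $N[N]_t^2$, such that $\mu(K)=q^{\deg}$.
\end{lemma}

\begin{proof}
Write $\cS(\bH)=\cS(\bA)\otimes\cS(\bA)$ and induce the counit of the second factor. This gives a module in $\Ind\cC$, isomorphic to $\cS(\bA)$. Its fiber at the trivial point is $\ad$, which has dimension $N^3$ and character $N[N]_t^2$. On this module the action through $\mu$ is the adjoint action. Indeed, the $*$-action on a simple module is by a character of $\fu$, which must be trivial.

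Over $T^2$, the fibers form a graded bundle of matrix algebras. Locally it is the endomorphism bundle of a graded vector bundle, whose grading is unique up to shift. The operator $\mu(K)q^{-\deg}$ is a scalar with $N$-th power $1$, so it is locally constant, and a shift makes it $1$. The character is then locally constant up to a power of $t^N$. Since $T^2$ is connected, the claim follows.
\end{proof}

\subsection{The case of a diagonal shadow}\label{sec:diag}

Let $\rho$ be diagonal and not central. By Lemma \ref{lem:untwist}, $L_\rho$ is the graded tensor product of $g$ fibers of $\cS(\bH)$ and of the algebras $U_{x_p}$ for $p\neq p_0$. The element $\mu(K)$ is the product of the corresponding elements of the factors.

The simple $U_{x_p}$-module of color $(z_p,d_p)$ is a highest weight module. If $K$ acts by $\zeta q^{d_p-1}$ on its top vector, then $\Omega$ acts by $-\zeta q^{d_p}-\zeta^{-1}q^{-d_p}$. So it has a grading with character $[d_p]_t$ such that $K=\zeta_pq^{\deg}$. The same holds for $V_0$ at $p_0$. (The opposite convention for $K^N$ inverts all the $\zeta_p$. This is harmless because $\Phi(t)=\Phi(t^{-1})$.)

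Over a finite-dimensional $\Z$-graded algebra, the graded simple modules are the simple modules, each with a grading that is unique up to shift. By Lemmas \ref{lem:VV} and \ref{lem:handle}, the simple $L_\rho$-modules in $\cC_T$ attached to a coloring are therefore the shifts $Y_m$ of $V\otimes V_0$, with
\[
\ch Y_m=t^mN^g[N]_t^{2g}\prod_p[d_p]_t=t^m[N]_t^2\,\Phi(t).
\]
The condition $K=q^{\deg}$ reads $q^m=\prod_p\zeta_p$. By Lemma \ref{lem:proj}, $Y_m$ is projective. By Lemma \ref{lem:A1}, $\dim Y_m^\natural$ is the constant term of $t^m\Phi$, which is the coefficient of $t^m$ in $\Phi$. Together with Lemmas \ref{lem:natural} and \ref{lem:descent} and Proposition \ref{prop:wrt}, this proves Theorem \ref{thm:closed}(2) for $n\geq1$.

\subsection{The case of an irreducible shadow}

Here $H=\{\pm1\}$. Since $L$ is even, a simple object is purely even or purely odd, and odd objects have no invariants. By Lemma \ref{lem:VV} and \eqref{eq:dimV}, Theorem \ref{thm:closed}(1) for $n\geq1$ follows from the next proposition.

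\begin{proposition}
If $\rho$ is irreducible, every finite-dimensional $L_\rho$-module $Y$ in $\fu$-modules satisfies $\dim Y^{\inv}=N^{-3}\dim Y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:descent} and the remark after it, the statement only depends on the orbit of $\rho$. By Lemma \ref{lem:proj}, both sides are additive in short exact sequences.

\textit{Step 1: reduction to $r=2$.} We claim that $\rho$ is irreducible on some pair of disjoint arcs based at $a$. Take disjoint arcs generating the fundamental group, and suppose that every pair of them has a common eigenline. Since there is no global one, three of them, say $\alpha,\beta,\delta$, have eigenlines $\{l_1,l_2\}$, $\{l_1,l_3\}$, $\{l_2,l_3\}$, with the $l_i$ distinct. After renaming, an endpoint of $\alpha$ is adjacent to an endpoint of $\beta$ among these six endpoints. Sliding $\alpha$ over $\beta$ gives an arc disjoint from $\delta$, whose holonomy is a product of $\rho(\alpha)^{\pm1}$ and $\rho(\beta)^{\pm1}$. It fixes neither $l_2$ nor $l_3$, which proves the claim.

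A neighborhood of $a$ and the two arcs is $\bH$ or $\bA\circledast\bA$. Restricting $Y$ to its algebra, we may assume that $\bS^*$ is one of these two surfaces and that $Y=V\otimes V_0$ is simple. Then $\dim V=N^3$ for $\bH$. For $\bA\circledast\bA$ we have $\dim V=N^2$, because irreducibility forces all three peripheral holonomies to be non-central.

\textit{Step 2: $x\neq\pm1$.} The module $U_x^*$ has $N^2$ composition factors, all of dimension $N$, and $V_0$ is one of them. The invariants of $V\otimes U_x^*$ are $\Hom_U(U_x,V)$, of dimension $\dim V$. Each composition factor contributes zero or a simple $S$-module. Such a module has dimension at most $N$ for the once-punctured torus \cite{FKL2}, and dimension $1$ for the thrice-punctured sphere, whose algebra is commutative. In both cases the bound is $N^{-2}\dim V$. So every factor attains it, as required.

\textit{Step 3: $x=\pm1$.} Then $\bS^*=\bH$ and $x=-1$. The two generators anticommute, so we may assume that the holonomy of one of them, $\alpha$, is $x'=\diag(i,-i)$. Cutting along the closed curve $\alpha$ leaves a copy of $\bA\circledast\bA$ with the same collar. Both of its holonomies are equal to $x'$. By Lemma \ref{lem:untwist} its fiber algebra is $U_{x'}\otimes U_{x'}$, which is semisimple.

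As a module over this algebra, $V$ is a sum of $N$ simple modules of dimension $N^2$, with parameters $(\zeta,\zeta')$ satisfying $\zeta^N=\zeta'^N=i$. The two peripheral curves are isotopic in $\bH$, so $\zeta=\zeta'$. The algebra $U_{x'}$ generated by the arc $\alpha$ embeds in $\cS(\bH)_\rho=\End(V)$. So each of the $N$ values of $\zeta$ occurs, and it occurs exactly once.

Let $d=\dim V_0$, and apply Section \ref{sec:diag} to the thrice-punctured sphere. There $\Phi=[d]_t$. The summand with parameter $\zeta$ contributes to $\dim Y^{\inv}$ the coefficients of those $t^m$ for which $q^m=-\zeta^2$. As $\zeta$ varies, $-\zeta^2$ runs once through the $N$-th roots of unity. The total is $d=N^{-3}\dim Y$.
\end{proof}

\subsection{The case of a central shadow}

Using the action of $H^1(\Sigma\setminus\cP;\Z/2)$, we may assume that $\rho$ is trivial. Each $W_d$ is a module over $\cS(\bA)_1=\fu$ in $\cC$, through the double braiding. By Lemma \ref{lem:handle} and fusion,
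\[
V=\ad^{\otimes g}\otimes\bigotimes_{p\neq p_0}W_{d_p}
\]
is an $L_\rho$-module in $\cC$. On each factor the moment map gives the original $U$-action. So the map $\varphi$ in the proof of Lemma \ref{lem:untwist} turns this braided tensor product into the ordinary one. Hence these $V$ are exactly the simple $L_\rho$-modules.

The map $L_\rho\to\prod_V\End(V)$ is thus a surjection of algebras in $\cC$ with nilpotent kernel. The $\End(V)$-modules in $\cC$ are the $V\otimes M$ with $M\in\cC$. So the simple $L_\rho$-modules in $\cC$ are the
\[
Y\otimes\Fr(\C^k),\qquad Y=\ad^{\otimes g}\otimes\bigotimes_{p\in\cP}W_{d_p},\qquad k\geq1 .
\]

Evaluation at $v_0$ is a morphism of $G$-modules $\Hom_\fu(Q,Y)\to Y^\fu$. Let $Y^\circ$ be its image. Since $G$ is reductive and $\fu$ acts trivially on $\Fr(\C^k)$,
\[
(Y\otimes\Fr(\C^k))^\natural=(Y^\circ\otimes\C^k)^G .
\]
Its dimension is the multiplicity of $\C^k$ in $Y^\circ$. Lemma \ref{lem:A2} shows that $Y^\circ$ has character $\Theta(s)$. Together with Lemmas \ref{lem:natural} and \ref{lem:descent} and Proposition \ref{prop:wrt}, this proves Theorem \ref{thm:closed}(3) for $n\geq1$.

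\subsection{Removing a puncture: end of the proof of Theorem \ref{thm:closed}}\label{sec:fill}

Let $\cP=\{p_0\}$, and let $\kappa$ be the kernel of the surjection $S\to\cS(\Sigma,\emptyset)$. The formulas of Theorem \ref{thm:closed} for $n=0$ are those for $n=1$ with $x_{p_0}=1$ and $d_{p_0}=1$. It therefore remains to prove the following.

\begin{lemma}
A simple $S$-module is killed by $\kappa$ if and only if its coloring has $x_{p_0}=1$ and $d_{p_0}=1$.
\end{lemma}

\begin{proof}
A WRT representation with $d_{p_0}=1$ is one of the unpunctured surface. The others have $z_{p_0}\neq-q-q^{-1}$, so they are not killed by $\kappa$.

For the remaining modules, consider the subobject $\mathfrak j=L\,\mu(\ker\epsilon)$ of $L$. The boundary-parallel arc minus the trivial arc defines a morphism $W^{\otimes2}\to L$, and $\mathfrak j$ is the image of the induced morphism $L\otimes W^{\otimes2}\to L$. By Lemma \ref{lem:full}, the invariants of $L\otimes W^{\otimes 2}$ are spanned by tangles with two endpoints. Their images are the differences of two links related by a slide across $p_0$, and these differences span $\kappa$. As $\natural$ preserves surjections, $\mathfrak j^\natural\subset\kappa\subset\mathfrak j$.

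Let $Y\in\cA$ be simple and $0\neq y\in Y^\natural$. The subobject $\mathfrak jy$ is $0$ or $Y$. In the first case $\kappa y=0$. In the second case $\mathfrak j^\natural y=Y^\natural$, so $\kappa y\neq0$. Thus $\kappa$ kills $Y^\natural$ if and only if $\mu(h)y=\epsilon(h)y$ for all $h$. Since $y$ is invariant and generates $Y_\rho$, this says that the $*$-action of $U$ on $Y_\rho$ is trivial. That is the case exactly when $x_{p_0}=1$ and $d_{p_0}=1$.
\end{proof}

\subsection{Azumaya loci}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A boundary circle with $\ell'$ punctures, $i$ of which lie in $J(\rho)$, contributes $i$ to $|J(\rho)|+e(\rho)$ if $\ell'-i$ is odd, and $i+1$ otherwise. This is minimal exactly when $i=0$, or when $i=1$ and $\ell'$ is even. A generic $\rho$ has $J(\rho)=\emptyset$ and all $d_p=N$. Theorem \ref{thm:open} now gives the claim.

(2) Put $f=2g-2+n$. The maximal dimension is $N^{g+f-1}$ \cite{FKL2}, so Theorem \ref{thm:closed}(1) settles the case of irreducible $\rho$.

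Let $\rho$ be diagonal and not central. Then $\Phi$ is $N^g$ times a product of $f$ factors $[d]_t$ with $d\leq N$. (If $g=0$, at least two of the $d_p$ equal $N$.) A coefficient of such a product is at most $N^{f-1}$, because monomials chosen in the first $f-1$ factors determine the last one. Equality would require these factors to be $[N]_t$ and every choice to be completable. For $f\geq3$ the partial degrees take more than $N$ values, so this is impossible.

Finally, the spectrum of the center consists of the pairs $([\rho],(z_p))$ with $T_N(z_p)=-\tr x_p$ \cite{FKL1}. Such a pair with $\rho$ central is a limit of pairs with $\rho$ diagonal and not central. The Azumaya locus is open, so it does not contain this pair.
\end{proof}

\appendix
\section{Two character computations}

We work in $\cC_T$. Let $\sigma$ be the one-dimensional object of degree $N$. For $Y\in\cC_T$, put
\[
\mathsf e(Y)=\bigl\langle\ch Y/[N]_t^2\bigr\rangle=\frac{\langle(t-t^{-1})^2\ch Y\rangle}{(s-s^{-1})^2}.
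\]
This is additive in $Y$, and $\mathsf e(Y\otimes\sigma)=s\,\mathsf e(Y)$.

\begin{lemma}\label{lem:A1}
If $Y$ is projective, the graded space $Y^\fu$ has character $\mathsf e(Y)$.
\end{lemma}

\begin{proof}
Up to powers of $\sigma$, the indecomposable projectives have characters $[N]_t$ and $[N]_t(t^i+t^{-i})$ for $1\leq i\leq N-1$. The one with $i=N-1$ is $Q$. It has a one-dimensional space of $\fu$-invariants, in degree zero, and the others have none. Now $(t-t^{-1})^2[N]_t=(t-t^{-1})(s-s^{-1})$ and $\langle t-t^{-1}\rangle=0$. Moreover $\langle(t-t^{-1})(t^i+t^{-i})\rangle$ equals $s-s^{-1}$ for $i=N-1$, and $0$ for the other $i$.
\end{proof}

\begin{lemma}\label{lem:A2}
For $Y=\ad^{\otimes g}\otimes\bigotimes_pW_{d_p}$, the image $Y^\circ$ of $\Hom_\fu(Q,Y)\to Y^\fu$ has character $\Theta(s)$.
\end{lemma}

\begin{proof}
Write $\equiv$ for isomorphism up to projective summands. Ostrik's theorem \cite[Section 1.3]{Os} gives
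\[
\ad\equiv\bigoplus_{i=0}^{(N-3)/2}\Bigl(W_{2i+1}^{\oplus2}\oplus W_{N-1-2i}\otimes(\sigma\oplus\sigma^{-1})\Bigr)^{\oplus(\frac{N-1}2-i)} .
\]
Up to $\equiv$, the $W_d$ with $d<N$ obey the truncated Clebsch--Gordan rule. In particular $\pi=W_{N-1}$ satisfies $\pi\otimes W_d\equiv W_{N-d}$, and a product of $W_d$ with odd $d$ is a sum of such objects. The same rule shows that $\mathfrak h=\bigoplus_{d<N\text{ odd}}W_d\otimes W_d$ contains $W_{2i+1}$ with multiplicity $\frac{N-1}2-i$. Hence
\[
\ad\equiv\mathfrak h\otimes\Lambda,\qquad\Lambda=W_1\oplus W_1\oplus\pi\otimes(\sigma\oplus\sigma^{-1}).
\]

It follows that $Y=Y'\oplus Y''$, where $Y'$ is projective and $Y''$ is a sum of non-projective simple objects. Every $\fu$-morphism $Q\to Y''$ kills $v_0$, so $Y^\circ=Y'^{\,\fu}$. By Lemma \ref{lem:A1}, its character is
\[
\mathsf e(Y)-\mathsf e(Y'')=\langle\Phi\rangle-\mathsf e(Y'').
\]

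If some $d_p=N$, then $Y''=0$ and $v=0$, and we are done. Otherwise $Y\equiv M\otimes\pi^{\otimes\nu}\otimes\Lambda^{\otimes g}$. Here $M$ is the product of $\mathfrak h^{\otimes g}$ and of the $W_{d_p}$, with each even $d_p$ replaced by $N-d_p$. Up to $\equiv$, it is a sum of $W_d$ with $d$ odd. By the Verlinde formula it contains $W_1$ with multiplicity $v$.

Put $c=s+s^{-1}$. For $d<N$ we have $\mathsf e(W_d)=0$, with the two exceptions
\[
\mathsf e(W_1)=\frac{-2}{c^2-4},\qquad\mathsf e(\pi)=\frac c{c^2-4}.
\]
The graded multiplicities of $W_1$ and $\pi$ in $Y''$ are $vA_+$ and $vA_-$, where $A_+\pm A_-=(\pm1)^\nu(2\pm c)^g$. Therefore
\[
\mathsf e(Y'')=v\,\frac{cA_--2A_+}{c^2-4}=\frac v2\Bigl((2+c)^{g-1}+(-1)^\nu(2-c)^{g-1}\Bigr).\qedhere
\]
\end{proof}

\end{document}
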